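\documentclass{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\newcommand{\matR}{\mathbb{R}}
\newcommand{\matQ}{\mathbb{Q}}
\newcommand{\matZ}{\mathbb{Z}}
\newcommand{\matH}{\mathbb{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\gs}{g_{\mathrm{sm}}}
\newcommand{\gt}{g_{\mathrm{top}}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\tb}{\mathrm{tb}}

\title{Smooth and topological genus differ in hyperbolic 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every arithmetic hyperbolic four-manifold, closed or cusped, has finite covers in which the smooth minimal genus of a homology class exceeds the topological one by an arbitrarily large amount.
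\end{abstract}

\maketitle

\section*{Introduction}

A class $\alpha \in H_2(M;\matZ)$ in a smooth 4-manifold has two minimal genera: the least genus $\gs(\alpha)$ of a smoothly embedded surface representing it, and the least genus $\gt(\alpha)$ of a locally flat one. That they can differ, as they do in $S^2 \times S^2$ \cite{Kug} and $\mathbb{CP}^2$ \cite{KM,Ru1}, is a basic manifestation of the gap between the smooth and topological categories in dimension four. In this paper manifolds and surfaces are connected and oriented, and hyperbolic manifolds are complete.

Surfaces with odd self-intersection have been found in closed hyperbolic 4-manifolds by Martelli, Riolo and Slavich \cite{MRS1}, and in cusped ones by Riolo and Rizzi \cite{RR}. The intersection form, however, does not see the smooth structure. Exotic phenomena on closed aspherical 4-manifolds are recent \cite{DHHRS,KLMM}, and to our knowledge the literature contains no finite-volume hyperbolic 4-manifold where the two genera differ. We find such manifolds above every arithmetic one:

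\begin{thm} \label{thm:main}
Let $M$ be an arithmetic hyperbolic $4$-manifold, closed or cusped. For every $h \geq 1$ there are a finite cover $M' \to M$ and a class $\alpha \in H_2(M';\matZ)$ such that
$$\gs(\alpha) \geq \gt(\alpha) + h.$$
\end{thm}

Lower bounds on $\gs$ usually come from the Seiberg--Witten invariants of the ambient manifold, and these vanish for some hyperbolic 4-manifolds \cite{AL}. We need no information on those of $M'$. We show instead that a surface of small genus representing $\alpha$ lifts to an infinite cover that we can describe completely, and apply an adjunction inequality there.

Given a knot $J \subset S^3$, let $N(J,g,e)$ be obtained from $B^4$ by attaching along $J$, with framing $e$, the product of $D^2$ and a genus-$g$ surface with one boundary circle. It is a regular neighbourhood of a closed genus-$g$ surface with self-intersection $e$ and a cone point of type $J$. We write $K^r$ for the reverse of a knot $K$, which is not its mirror image. The geometric heart of the paper is the following.

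\begin{thm} \label{thm:knots}
Let $M$ be an arithmetic hyperbolic $4$-manifold and $K$ a knot. There are integers $e$ of arbitrarily large absolute value with this property: every finite cover of $M$ is covered by convex cocompact manifolds diffeomorphic to the interior of $N(K \# K^r, g, e)$, with $g$ arbitrarily large.
\end{thm}

A \emph{spine} of a 4-manifold is here a closed embedded surface whose inclusion is a homotopy equivalence. Taking as $K$ the unknot, or the knot of Section \ref{sec:stein}, we get:

\begin{cor} \label{cor}
Every arithmetic hyperbolic $4$-manifold is covered by
\begin{enumerate}
\item convex cocompact plane bundles over closed surfaces, with Euler number arbitrarily large in absolute value;
\item a convex cocompact manifold with a locally flat spine and no smooth spine.
\end{enumerate}
\end{cor}

Hyperbolic structures on non-trivial plane bundles go back to Gromov, Lawson and Thurston \cite{GLT}, Kuiper \cite{Kui} and Kapovich \cite{Ka}. Some closed hyperbolic manifolds covered by such bundles are built in \cite{MRS1,MRS2}, and a cusped one in \cite{RR}, all from particular right-angled polytopes.

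Knotted cone points also appear in \cite{GLT}. As Belegradek and Liu explain \cite{BL}, that construction applies either to torus knots, or to any knot accompanied by its mirror image, in which case the singularities cancel. Belegradek and Liu exhibit manifolds with a locally flat spine and no smooth one in pinched negative curvature. Corollary \ref{cor} provides them in constant curvature.

Like \cite{GLT,MRS1,MRS2,RR}, we build a piecewise geodesic surface and thicken it. We use no tessellation: the pieces are cut from closed geodesic surfaces of $M$. The point is to close up the cone over $K$ while creating only unknotted further vertices, and this follows from a simple identity among spherical polygons (Lemma \ref{lem:balanced}).

The method does not reach non-arithmetic manifolds. Nor does it decide whether a closed hyperbolic 4-manifold can have an exotic smooth structure.

Section \ref{sec:summary} outlines the argument and Section \ref{sec:polygons} introduces the polygons. Theorems \ref{thm:knots} and \ref{thm:main} are proved in Sections \ref{sec:constr} and \ref{sec:genus}, respectively.

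\section{Summary} \label{sec:summary}

We draw $K$ as a polygon $P$ with rational vertices in the unit tangent sphere at a rational point of $M$. Each vertex of $P$ is then tangent to a closed geodesic, and each side to a closed geodesic surface. The cone over $P$ can be prolonged along one of these geodesics for many turns, and then attached to the cone over another polygon with a matching corner. We add to $P$ some quadrilaterals and pentagons so that all corners match. These have too few sides to be knotted.

Two copies of the resulting ribbon graph are completed to a closed surface $\Sigma$ with two knotted points. Its vertices are far apart, and this allows us to thicken it explicitly to a complete hyperbolic manifold $X$. The latter covers $M$ and is the interior of $N = N(K \# K^r,g,e)$.

For Theorem \ref{thm:main} we take $K$ topologically slice with large Thurston--Bennequin number, and embed a very large part of $X$ in a finite cover $M'$. Let $\alpha = [\Sigma]$. Since $\alpha \cdot \alpha \neq 0$, every surface $S$ representing $\alpha$ meets $\Sigma$. If $S$ has genus less than $g+h$, an area estimate shows that its fundamental group has image generated by $\pi_1(\Sigma)$ and $2h$ more elements. We prove that the compact subsets of the corresponding cover embed in a Stein domain built from $N$, where $S$ cannot be smooth.

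\section{The polygons} \label{sec:polygons}

Every arithmetic lattice of $\matH^4$ is of simplest type \cite{VS}. So there are a totally real field $k \subset \matR$ and a quadratic form $q$ on $k^5$ of signature $(4,1)$, definite at the other real places, such that $\pi_1(M)$ is commensurable with $\mathrm{SO}(q,\mathcal{O}_k)$. Every finite cover of $M$ is finitely covered by $\matH^4/\Gamma$ for some $\Gamma < \mathrm{SO}(q,\mathcal{O}_k)$ that is \emph{neat} \cite{Bo}; in particular, no eigenvalue of an element of $\Gamma$ is a root of unity other than $1$. We fix such a $\Gamma$. The choices made in this section do not depend on it.

Call a geodesic or plane of $\matH^4$ \emph{anisotropic} if it is cut out by a subspace $U \subset k^5$ on which $q$ is anisotropic. Its stabiliser in $\Gamma$ acts cocompactly on it \cite{Bo}. It acts on $U^\perp$ through a finite group, hence trivially by neatness. Therefore:
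\begin{itemize}
\item the stabiliser of an anisotropic geodesic is generated by a pure translation;
\item an anisotropic plane $\Pi$ projects to a closed orientable immersed surface $S_\Pi$, whose normal bundle has trivial holonomy.
\end{itemize}
Neatness also implies that the cusp subgroups consist of Euclidean translations.

Fix a point $x \in \matH^4$ represented by a vector of $k^5$, and let $V \subset k^5$ be its orthogonal complement. Then $V$ is dense in $T_x\matH^4$. Some vectors of $T_x\matH^4$ are in \emph{general position} if any four of them are independent.

\begin{lemma} \label{lem:dense}
The $s$-tuples of vectors of $V$ in general position, any two of which are tangent to an anisotropic plane, are dense in $(T_x\matH^4)^s$. The anisotropic planes through an anisotropic geodesic are dense among all the planes through it.
\end{lemma}
\begin{proof}
If $k \neq \matQ$ then $q$ is anisotropic and both statements are clear, so let $k = \matQ$. For an odd prime $p$, a ternary form over $\matQ_p$ is anisotropic if it is the sum of an anisotropic unimodular binary form and $\langle p \rangle$. Anisotropy is an open condition, and a unimodular ternary form represents $p$.

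For the first statement, assign to each pair of indices its own odd prime $p$, at which the line of $x$ and $V$ are unimodular. Take a vector $u$ in a unimodular lattice of $V \otimes \matQ_p$ such that $-q(x)q(u)$ is a non-square unit, and then $v \perp x,u$ with $q(v) = p$. By weak approximation, we can approximate any real $s$-tuple by a rational one in which each pair is $p$-adically close to its $(u,v)$. General position is open and dense.

For the second, let the geodesic be cut out by $U$. There is an odd prime $p$ at which $U$ and $U^\perp$ are unimodular and $U$ stays anisotropic. Apply weak approximation in $U^\perp$.
\end{proof}

A \emph{polygon} is a cyclic sequence $(v_1, \ldots, v_n)$ of at least four vectors of $T_x\matH^4$ in general position. Joining their directions by shortest arcs, called \emph{sides}, we get a knot in the unit sphere $S^3$. The \emph{corners} of the polygon are the triples $(v_{i-1},v_i,v_{i+1})$. The corners $(u,v,w)$ and $(u,-v,w)$ are said to be \emph{opposite}.

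Let $P = (v_1, \ldots, v_n)$ be a polygon, and let $a,b$ be such that $v_1, \ldots, v_n, a, b$ are in general position. Let $\calL$ be the following list of polygons, where $i$ ranges in $\matZ/n\matZ$:
\begin{enumerate}
\item the polygon $P$;
\item the quadrilaterals $Q_i = (a,b,v_i,v_{i+1})$;
\item the $31$ pentagons obtained from each $R_i = (a,b,v_{i-1},v_i,v_{i+1})$ by changing the sign of a non-empty set of entries.
\end{enumerate}
A pentagon is \emph{odd} if an odd number of signs has been changed. All the other polygons are \emph{even}.

\begin{lemma} \label{lem:balanced}
The corners of the polygons of $\calL$ can be arranged in pairs of opposite corners, one from an even polygon and one from an odd polygon. The graph with a vertex for each polygon and an edge for each pair is connected. Every polygon of $\calL$ other than $P$ is unknotted.
\end{lemma}
\begin{proof}
The corners of $R_i$ are
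$$(v_{i+1},a,b),\quad (a,b,v_{i-1}),\quad (b,v_{i-1},v_i),\quad (v_i,v_{i+1},a),\quad (v_{i-1},v_i,v_{i+1}),$$
and those of $Q_i$ are
$$(v_{i+1},a,b),\quad (a,b,v_i),\quad (b,v_i,v_{i+1}),\quad (v_i,v_{i+1},a).$$
So $P, Q_1, \ldots, Q_n$ have altogether the same corners as $R_1, \ldots, R_n$. Among the $32$ sign changes of $R_i$, including $R_i$ itself, changing the sign of one entry pairs the corner at that entry with an opposite one. The graph of this pairing is the 1-skeleton of a 5-cube. Now replace the $R_i$ with $P$ and the $Q_i$. What is left of each cube is connected and adjacent to $P$, and each $Q_i$ is adjacent to one of these, so the graph is connected.

A polygon with at most five sides in an open hemisphere projects centrally to a Euclidean polygon, which is unknotted \cite{Ra}. Four independent vectors always lie in an open hemisphere. Five vectors $w_1, \ldots, w_5$ in general position that do not are the vertices of a geodesic triangulation of $S^3$, isomorphic to the boundary of the 4-simplex. The pentagon then bounds the disc $w_1w_2w_3 \cup w_1w_3w_4 \cup w_1w_4w_5$.
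\end{proof}

We now frame the polygons of $\calL$ compatibly with the pairing. For each side $(u,v)$ choose a unit vector $\nu(u,v)$ orthogonal to $u$ and $v$, the same for all four sides $(\pm u, \pm v)$. For each corner $(u,v,w)$, the projections of $u$ and $w$ span two rays in the 3-space $v^\perp$. Choose a curve in $v^\perp$ that misses both rays and coincides, outside a compact set, with their translates by $\nu(u,v)$ and $\nu(v,w)$. We use the same curve for opposite corners.

At a small scale, these data describe a push-off of each $Q \in \calL$ in $S^3$. Let $\fr(Q)$ be its linking number with $Q$, and set
$$\fr(\calL) = \sum_{Q \in \calL} \fr(Q).$$

\begin{lemma} \label{lem:choice}
For every knot $K$, one can choose $v_1, \ldots, v_n, a, b \in V$ as in Lemma \ref{lem:dense}, and the framings, so that $P$ has type $K$ and $|\fr(\calL)|$ is arbitrarily large.
\end{lemma}
\begin{proof}
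Add $m$ small kinks to a polygonal representative of $K$, and flatten each of them until it has a double point interior to two sides. We can do this keeping any three consecutive vertices independent. For generic $a$ and $b$, the $Q_i$ and $R_i$ are still polygons, because they involve at most three consecutive $v_i$.

Choose the framing data continuously on a small ball around this configuration in $(T_x\matH^4)^{n+2}$. There, $\fr$ is constant for all the quadrilaterals and pentagons. The $2^m$ ways to resolve the double points occur on non-empty open subsets of the ball, and all give a polygon $P$ of type $K$. A crossing change alters $\fr(P)$ by $\pm 2$, so $\fr(\calL)$ takes $m+1$ distinct values on these open sets. Each of them contains a tuple as in Lemma \ref{lem:dense}.
\end{proof}

\section{The construction} \label{sec:constr}

Here we prove Theorem \ref{thm:knots}, for $\calL$ given by Lemma \ref{lem:choice} and $e = 2\,\fr(\calL)$. After fixing some constants, we build the surface $\Sigma$ and its thickening $X$, and then identify $X$.

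\subsection{The cones and their shadows} \label{sec:cones}

The \emph{cone} over a polygon is the union of the geodesic rays of $\matH^4$ that leave $x$ in its directions. It consists of planar \emph{sectors}, one for each side, that meet along \emph{rays}. We also regard as a cone the union of two half-planes that share their boundary and make an angle in $[\pi/3, 2\pi/3]$. Its apex is any point of the common boundary, and it has two sectors and two rays. From now on, a cone is isometric to one of these or to the cone over a polygon of $\calL$.

The \emph{$t$-shadow} of a sector or half-plane is the set of points of $\matH^4$ whose orthogonal projection to its plane falls inside it, at distance at least $t$ from its boundary.

\begin{lemma} \label{lem:shadows}
There is $\rho > 3$ such that the following holds for every cone and every sufficiently large $L$.
\begin{enumerate}
\item The $(\rho-3)$-shadow of a sector misses the other sectors and their $(\rho-3)$-shadows.
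\item For each ray, consider the half-space that is orthogonal to it at distance $L/2-3$ from the apex and does not contain the apex. These half-spaces are disjoint, and each misses the $(\rho-3)$-shadows of the sectors not adjacent to its ray.
\item Inside such a half-space, for $|t - \rho| \leq 3$, the $t$-shadow of an adjacent sector coincides with that of the half-plane which contains the sector and has the ray in its boundary.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $z$ be in the $t$-shadow of a sector, and let $\ell$ be the geodesic containing one of its two rays. The projection of $z$ is at distance at least $t$ from $\ell$. So the angle around $\ell$ between $z$ and the sector is at most the angle of parallelism of $t$, which tends to $0$ as $t \to \infty$. Seen from the apex, the shadow thus lies in a thin spindle around the corresponding side, with sharp tips at its endpoints, and misses the tips. For large $t$ the spindles of distinct sides meet only at common tips. This gives (1).

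As $L \to \infty$, each half-space in (2) shrinks to the ideal endpoint of its ray, whence (2). The half-space is a union of fibres of the projection to the plane of an adjacent sector, and its projection is eventually far from the other boundary geodesic of that sector, if there is one. This gives (3).
\end{proof}

\subsection{The surface $\Sigma$} \label{sec:sigma}

Map the graph of Lemma \ref{lem:balanced} to $\matH^4/\Gamma$ as follows. Every vertex goes to the image of $x$. The edge that pairs $(u,v,w)$ with $(u,-v,w)$ runs along the closed geodesic tangent to $v$, for a whole number of turns of total length at least $L$. It leaves its two endpoints in the directions $v$ and $-v$.

Place at each vertex the cone over its polygon. Parallel transport along an edge is the identity. The sectors $(u,v)$ and $(u,-v)$ at its two ends therefore lie in the same half-plane along it, and so do $(v,w)$ and $(-v,w)$. Hence the neighbourhoods of the rays in the cones glue to a ribbon graph. It is orientable: orient each cone by the cyclic order of its polygon, reversed if the polygon is odd.

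A boundary cycle of the ribbon graph visits sectors $(u,v)$, $(u,-v)$, $(-u,-v)$, $(-u,v), \ldots$ and so lies in a single closed surface $S_\Pi$. It lifts to a bi-infinite broken geodesic in $\Pi$, whose segments have length at least $L$ and whose angles, measured on the side of the sectors, belong to a fixed finite subset of $(0,\pi)$. We fix $L$ so large that Lemma \ref{lem:shadows} holds and every such line is an embedded quasi-geodesic, with non-adjacent segments more than $2\rho+6$ apart. The line then bounds a convex region. The cycle represents a translation $\gamma \in \Gamma$ of $\Pi$, whose axis lies in this region. We may assume that its length is at least $L$, since the cycle has at least four edges. The part of the region between the line and the axis, modulo $\gamma$, is the \emph{crown} of the cycle.

Cyclic subgroups of surface groups are separable \cite{Sc}. So $S_\Pi$ has a finite cover where $\gamma$ lifts to a non-separating simple closed geodesic, with a collar as wide as we like. Cut this cover along $\gamma$, and attach the crown to the boundary component across which it continues the surface. We get a compact hyperbolic surface bounded by the given cycle and by one closed geodesic. Gluing these surfaces to the graph, one for each cycle, we obtain a compact orientable surface $\Sigma_1$ with geodesic boundary.

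Take two copies of $\Sigma_1$, with opposite orientations and the same map to $\matH^4/\Gamma$. Consider a boundary geodesic of $\Sigma_1$, with its $\gamma$ and $\Pi$. The axis of $\gamma$ is cut out by the image of $\gamma - 1$, so it is anisotropic. By Lemma \ref{lem:dense} it lies in an anisotropic plane $\Pi'$ at an angle in $[\pi/3,2\pi/3]$ from $\Pi$, and $\gamma$ preserves $\Pi'$. As before, cut a finite cover of $S_{\Pi'}$ along $\gamma$, and glue its two boundary components to the two copies of our geodesic.

The result is a closed, connected, oriented surface $\Sigma$ mapped to $\matH^4/\Gamma$. It is totally geodesic outside a graph $G$, made of the two copies of the original graph and of the gluing circles. We put one vertex on each circle, so that $\Sigma$ is a cone near every vertex of $G$ and all the edges have length at least $L$. We take the collars so wide that the $(\rho+3)$-neighbourhood of $G$ is just the union of the corresponding parts of the cones. By enlarging the finite covers, we can make the genus $g$ of $\Sigma$ arbitrarily large.

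\subsection{The thickening $X$} \label{sec:X}

Let $\Sigma_0 \subset \Sigma$ be the set of points at distance at least $\rho$ from $G$. Let $Z$ be the normal bundle of $\Sigma_0$, with the hyperbolic metric pulled back by the exponential map.

For each vertex $y$ of $G$, consider its cone in $\matH^4$. Remove from $\matH^4$ the interiors of the $\rho$-shadows of the sectors, and the open half-spaces beyond the hyperplanes that bisect the edges at $y$. Call $X_y$ what is left. It is star-shaped with respect to $y$, because along a geodesic ray from $y$ the projection to the plane of a sector also moves radially outwards.

By Lemma \ref{lem:shadows}, the boundary of $X_y$ has parts of two kinds. For each sector there is the union of the normal planes over a compact arc of $\partial \Sigma_0$, and we glue it to $\partial Z$. For each end of an edge there is the bisecting hyperplane with two shadows removed. We call it a \emph{wall}; it is star-shaped with respect to the midpoint of the edge. By Lemma \ref{lem:shadows}(3), the two ends of an edge give the same wall, and we identify the two copies. Let $X \supset \Sigma$ be the resulting space.

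\begin{prop} \label{prop:X}
The space $X$ is a convex cocompact hyperbolic manifold that covers $\matH^4/\Gamma$, and the inclusion $\Sigma \subset X$ is a homotopy equivalence.
\end{prop}
\begin{proof}
Around a boundary point the pieces fit together as they do in $\matH^4$, so $X$ is locally isometric to $\matH^4$. We claim that every $z \in X$ is the centre of an isometrically immersed unit ball. Orthogonal projections are 1-Lipschitz, so this is clear if $z \in Z$ lies over a point at distance at least $\rho+1$ from $G$. Otherwise, view $z$ in the copy of $\matH^4$ that contains some $X_y$, on the same side as $y$ of all the bisecting hyperplanes. By Lemma \ref{lem:shadows}, the unit ball around $z$ is tiled by parts of $X_y$, of at most one neighbouring $X_{y'}$, and of shadows lying over points at distance between $\rho$ and $\rho+2$ from $G$. The latter belong to $Z$ by our choice of collars. This proves the claim.

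So $X$ is complete. The maps of the pieces to $\matH^4/\Gamma$ agree and define a local isometry, which is therefore a covering. Every piece and every intersection of pieces meets $\Sigma$ in a homotopy equivalent subspace, so $\Sigma \subset X$ is a homotopy equivalence.

Finally, send the universal cover $\matH^4$ of $X$ to the universal cover $\tilde\Sigma$, by projecting the lifts of $Z$ to their bases and the lifts of the $X_y$ to their apexes. This map moves the points of $\tilde\Sigma$ a bounded amount. By the description of the unit balls, it sends points at distance less than $1$ to points at bounded distance. Hence $\tilde\Sigma$ is quasi-isometrically embedded in $\matH^4$, and $X$ is convex cocompact.
\end{proof}

\subsection{The topology of $X$} \label{sec:topology}

As in \cite{GLT,MRS2}, the self-intersection is concentrated at the vertices.

\begin{prop} \label{prop:N}
A regular neighbourhood of $\Sigma$ in $X$ is diffeomorphic to $N = N(K \# K^r,g,e)$.
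\end{prop}
\begin{proof}
By Lemma \ref{lem:balanced}, the surface $\Sigma$ is locally unknotted except at the two vertices with polygon $P$. The covering $X \to \matH^4/\Gamma$ preserves orientations, while the two copies of $\Sigma_1$ are oppositely oriented. So the two links are $K$ and $K^r$. The boundary of a ball around an arc of $\Sigma$ that joins the two vertices meets $\Sigma$ in $K \# K^r$, and outside this ball the neighbourhood is a disc bundle.

It remains to compute $\Sigma \cdot \Sigma$. The normal holonomy of each $S_\Pi$ is trivial, so $\nu(u,v)$ extends to a parallel normal field on every face with sectors $(\pm u, \pm v)$. Choose any parallel unit normal field on the remaining faces, and push all the faces slightly along these fields. Along an edge, join the two pushed faces by sweeping the curve chosen for its pair of corners. Do the same along the gluing circles, with any such curve. Now cone off near the vertices that carry a polygon. We get a surface homotopic to $\Sigma$ that meets it only near these vertices, with intersection number $\fr(Q)$ at a vertex with polygon $Q$. Thus $\Sigma \cdot \Sigma = 2\,\fr(\calL) = e$.
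\end{proof}

The next statement completes the proof of Theorem \ref{thm:knots}.

\begin{prop} \label{prop:interior}
The manifold $X$ is diffeomorphic to the interior of $N$.
\end{prop}
\begin{proof}
We first show that every compact set $A \subset X$ is carried into any open neighbourhood $U$ of $\Sigma$ by a diffeomorphism of $X$ that is the identity near $\Sigma$. We proceed in three steps, each valid for all $U$.

\emph{We can arrange that $A \cap Z \subset U$.} By Lemma \ref{lem:shadows}, the bundle $Z$ extends inside $X$ over the points at distance at least $\rho-2$ from $G$. Use the flow that contracts its fibres, cut off near the zero section and by a function on the base that equals $1$ on $\Sigma_0$.

\emph{We can also arrange that $A$ meets the walls inside $U$.} Call a point of a wall \emph{bad} if the segment from it to the midpoint of the edge is not contained in $U$. The bad points form a closed set that misses $\Sigma$. Apply the first step to $U$ minus this set. The bad points of $A$ now form a compact subset of the interior of the walls. So does the union of their segments, and it meets $\Sigma$ only at the midpoints. Take a vector field that is radial and inward on the walls, is non-zero along these segments except very near the midpoints, and has compact support disjoint from $Z \cup \Sigma$. Its flow brings the bad points of $A$ into $U$. The other points of $A$ in the walls move along their own segments, so they stay in $U$.

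\emph{We can arrange that $A \subset U$.} Repeat the last argument with the star-shaped pieces $X_y$ in place of the walls, using the second step in place of the first.

It follows that $X$ is an increasing union of diffeomorphic copies $N_1 \subset N_2 \subset \cdots$ of $N$, each in the interior of the next, and each obtained by adding a collar to any sufficiently thin regular neighbourhood of $\Sigma$. By uniqueness of collars, $N_{i+1}$ is obtained by adding a collar to $N_i$. The proposition follows.
\end{proof}

\section{The genus} \label{sec:genus}

We turn to Theorem \ref{thm:main}, and fix $h \geq 1$. We choose the knot, study the covers that are slightly larger than $X$, and then build $M'$.

\subsection{The knot $K$} \label{sec:stein}

Let $K$ be the connected sum of $h$ copies of the untwisted positive Whitehead double of the right-handed trefoil. Its Alexander polynomial is trivial, so it bounds a locally flat disc in $B^4$ by Freedman's theorem \cite[Theorem 11.7B]{FQ}. Replacing the two knotted cones with such discs, we see that $\Sigma$ is homotopic in $N$ to a locally flat surface of genus $g$.

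For the smooth bound we use the adjunction inequality, in the spirit of \cite{AM,DHHRS,Ru2}: a closed, smoothly embedded, homologically non-trivial surface $S$ in a Stein domain $W$ satisfies
$$2\,\mathrm{genus}(S) - 2 \geq S \cdot S + |\langle c_1(W), [S] \rangle|.$$
See \cite{LM} and \cite[Theorem 11.4.7]{GS}.

\begin{lemma} \label{lem:stein}
Suppose that $e \neq 0$ and $2g \geq e$. Let $W$ be a boundary connected sum of $N$ with some copies of $T^2 \times D^2$ and $S^1 \times B^3$. A closed, smoothly embedded surface $S \subset W$ with $S \cdot S = e$ has genus at least $g + 2h$.
\end{lemma}
\begin{proof}
A disc bundle over the genus-$g$ surface has a handle decomposition with $2g$ one-handles and one two-handle, whose attaching circle has a Legendrian representative with $\tb = 2g-1$; see \cite{Go} and \cite[Exercise 11.2.5]{GS}. We get $N$ by tying $K \# K^r$ in this circle and using the framing $e$.

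Each of the $2h$ Whitehead doubles has a Legendrian representative with $\tb = 1$ \cite{AM,Ru2}, and $\tb + 1$ is additive under connected sum. The new circle thus has $\tb = 2g+4h-1$. After $s = 2g+4h-2-e$ stabilisations of the appropriate sign, it has $\tb = e+1$ and rotation number at least $s$ in absolute value. So $N$ has a Stein structure with $|\langle c_1, [\Sigma] \rangle| \geq s$ \cite[Proposition 2.3]{Go}.

The other summands have Stein structures with $c_1 = 0$, and their intersection forms vanish. Hence $W$ is Stein, and the component of $[S]$ in $H_2(N)$ is $\pm[\Sigma]$. The adjunction inequality gives $2\,\mathrm{genus}(S) - 2 \geq e+s = 2g+4h-2$.
\end{proof}

In particular $N$ has no smooth spine, which proves Corollary \ref{cor}(2).

\subsection{The covers of small rank} \label{sec:rank}

Write $X = \matH^4/\Lambda$, and let $C \subset \matH^4$ be a closed, convex, $\Lambda$-invariant set such that $C/\Lambda$ is compact and contains $N$. We say that a finite-index subgroup $\Gamma' < \Gamma$ containing $\Lambda$ is \emph{$R$-sparse} if:
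\begin{enumerate}
\item[(a)] the points moved at most $R$ by some non-trivial element of $\Gamma'$ form a disjoint union of horoballs, called \emph{thin}, and such an element preserves the horoball that contains the point;
\item[(b)] the thin horoballs and the sets $\gamma C$, for $\gamma\Lambda \in \Gamma'/\Lambda$, are pairwise at distance at least $R$.
\end{enumerate}
There are no thin horoballs when $M$ is closed. The next proof adapts the minimal carrier graphs of White \cite{Wh} and Souto \cite{So}. It is essential that $R$ does not depend on $X$.

\begin{prop} \label{prop:rank}
For every $r \geq 1$ there is $R \geq 2$, depending only on $r$, with the following property. Let $\Gamma'$ be $R$-sparse, and let $H < \Gamma'$ be generated by $\Lambda$ and $r$ more elements. Then every compact subset of $Y = \matH^4/H$ has a neighbourhood that embeds, smoothly and preserving the orientation, in a manifold $W$ as in Lemma \ref{lem:stein}.
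\end{prop}
\begin{proof}
Let $\sigma$ be a unit-speed geodesic that leaves a closed convex set orthogonally, and let $O_\sigma(t)$ be the half-space beyond the hyperplane orthogonal to $\sigma$ at $\sigma(t)$. If $t \geq 1$, the shortest path from the convex set to a point of $O_\sigma(t)$ stays uniformly close to $\sigma$ up to time $t$. So there is a universal $\delta \geq 2$ such that, for two such geodesics from the same convex set,
\begin{equation} \label{eq:close}
O_\sigma(t) \cap O_{\sigma'}(t) \neq \emptyset \quad \Longrightarrow \quad d(\sigma(\tau),\sigma'(\tau)) \leq \delta \ \text{ for all } \tau \leq t.
\end{equation}
Set $c_j = 0$ for $j > 3r$, and define downwards, for $j = 3r, \ldots, 1$,
$$t_j = c_{j+1} + \delta + 2, \qquad c_j = 6r(2t_j+2) + 1.$$
We take $R = 2t_1+2$.

A \emph{carrier} is a connected space made of finitely many \emph{blocks} joined by arcs, with a $\pi_1$-surjective map to $Y$. One block is $C/\Lambda$. Each of the others is a point, or the quotient of a thin horoball by a subgroup of $H$ that preserves it. Blocks other than points map to $Y$ in the natural way. We require that the first Betti number of the graph of blocks and arcs, plus the number of horoball blocks, is at most $r$. An example is $C/\Lambda$ with $r$ loops. The \emph{cost} of a carrier with $j$ arcs is their total length plus $c_1 + \cdots + c_j$.

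Choose a carrier whose cost exceeds the infimum by less than $1$. Without raising the cost, we may remove the point blocks of valence one or two. An Euler characteristic count then gives $j \leq 3r$. We may also slide and straighten the arcs, so that they lift to shortest segments between the convex sets that cover their blocks.

\emph{Every arc has length at least $2t_j+2$.} Suppose that one has length $\lambda < 2t_j+2 \leq R$. We remove it as follows.
\begin{itemize}
\item If it joins a point to a different block, we contract it.
\item If it is a loop at a point, it is either trivial, and we delete it, or it represents an element $\gamma$ preserving a thin horoball $B$ around a lift of the point. In the latter case we replace the point and the loop with $B/\langle \gamma \rangle$.
\item If neither of its blocks is a point, the two convex sets coincide by (b). In the case of $C$, the arc is a loop representing an element of $\Lambda$, and we delete it. In the case of a horoball, we replace the arc and its one or two blocks with the quotient of the horoball by the group that they generate.
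\end{itemize}
We get a carrier with $j-1$ arcs, whose length has grown by at most $6r\lambda < c_j - 1$. This contradicts our choice.

\emph{The half-spaces $O_\sigma(t_j)$ are disjoint, as $\sigma$ ranges among the lifted ends of arcs that leave one lifted block.} Suppose that those of $\sigma \neq \sigma'$ meet. If $\sigma$ and $\sigma'$ lift the same end, the block is not a point, and by \eqref{eq:close} a non-trivial element moves $\sigma(1)$ by at most $\delta$. But $\sigma(1)$ is at distance $1$ from the lifted block, so by (b) it lies in no thin horoball. This contradicts (a).

If they lift different ends, add a point block at $\sigma(t_j)$, and replace the initial part $\sigma'([0,t_j])$ with the segment from $\sigma(t_j)$ to $\sigma'(t_j)$. Up to homotopy this just slides an endpoint, so we get a carrier with $j+1$ arcs. By \eqref{eq:close} the cost has dropped by at least $t_j - \delta - c_{j+1} = 2$, again a contradiction.

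Now let $H_u$ be the group of a block $u$. Remove from $\matH^4/H_u$ the open half-spaces beyond the hyperplanes that bisect the arcs at $u$. By the two claims, they are embedded, miss the block, and their lifts are at distance at least $2$ from each other. Gluing these pieces in pairs along the hyperplanes, we get a complete hyperbolic manifold that contains the carrier and covers $Y$. The covering is $\pi_1$-surjective, so this manifold is $Y$.

Each $\matH^4/H_u$ is the interior of a compact manifold $W_u$, which is $N$ or $T^i \times D^{4-i}$ with $0 \leq i \leq 3$. Let $A \subset Y$ be compact. After an isotopy that contracts the gluing hyperplanes radially, $A$ meets each of them in a small disc around the midpoint of its arc. Shrink each $W_u$ slightly into $\matH^4/H_u$, so that its interior still contains the relevant part of $A$ and the discs. Prolong each arc beyond its midpoint, inside the removed half-space, until it first meets $\partial W_u$, and attach one-handles to the $W_u$ at these pairs of points. By stretching collars of the discs along the prolonged arcs and the handles, we embed a neighbourhood of $A$ in the resulting manifold.

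When $W_u = T^3 \times D^1$, all the arcs move away from the horoball, so they end on the same boundary component. We fill the other one with $T^2 \times D^2$, turning $W_u$ into $T^2 \times D^2$. The manifold now has the required form.
\end{proof}

\subsection{The 4-manifold $M'$} \label{sec:M}

Let $R$ be given by Proposition \ref{prop:rank} for $r = 2h$. We make three choices, in this order.

First, start from any neat group as in Section \ref{sec:polygons}, and choose an invariant family of horoballs at its parabolic points, pairwise at distance at least $R$. The elements that move by at most $R$ some point within distance $R$ of the complement of the horoballs form finitely many conjugacy classes. By residual finiteness, there is a finite-index subgroup $\Gamma$ that contains none of them but the identity. So a non-trivial element of $\Gamma$ can move a point by at most $R$ only if it preserves a horoball of the family containing that point. The displacement of a Euclidean translation is constant on horospheres. Therefore every finite-index subgroup of $\Gamma$ satisfies (a), with thin horoballs at distance at least $R$.

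Second, build $X = \matH^4/\Lambda$ with $\Lambda < \Gamma$, for the knot $K$ of Section \ref{sec:stein}, with $e \neq 0$ and $g > \max(h,|e|)$. The non-trivial elements of $\Lambda$ are loxodromic, so they move every point by more than $R$.

Third, let $D = 2R + 60g + 5$. Geometrically finite subgroups of arithmetic lattices of simplest type are separable \cite{BHW}. By Scott's criterion \cite{Sc}, there is a finite-index subgroup $\Gamma' < \Gamma$ containing $\Lambda$ such that the $D$-neighbourhood $X_D \subset X$ of $C/\Lambda$ embeds in $M' = \matH^4/\Gamma'$. The translates of $C$ are then at distance at least $2D$ from each other. So a point within distance $R$ of $C$ is moved more than $R$ by every non-trivial element of $\Gamma'$, and $\Gamma'$ is $R$-sparse.

We set $\alpha = [\Sigma] \in H_2(M';\matZ)$. Note that $\alpha \cdot \alpha = e \neq 0$.

\begin{prop} \label{prop:area}
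Let $S$ be a closed surface of genus $g' < g+h$, and let $f \colon S \to M'$ be a continuous map that represents $\alpha$. Then $g' \geq g$, and $f_*\pi_1(S)$ is conjugate to a subgroup generated by $\Lambda$ and $2h$ more elements.
\end{prop}
\begin{proof}
Since $M'$ is aspherical, $S$ is not a sphere. Straightening a triangulation with $4g'-2 < 8g$ triangles and smoothing, we may suppose that $f$ is smooth with area at most $30g$. Let $\varphi \colon M' \to \matR$ be a smooth 2-Lipschitz function within $1/2$ of the distance from $C/\Lambda$. By the coarea formula, $\varphi \circ f$ has a regular value in $[2,D-2]$ whose level curves have images of total length less than $1$. Each of these images lies in an embedded ball of radius $1/2$ contained in $X_D \setminus \Sigma$, and bounds a singular disc there.

Cut $S$ along the level curves and cap off with the discs. We get closed surfaces $S_1, \ldots, S_p$ mapped to $M'$, whose classes add up to $\alpha$. The union of $S$ and the discs is homotopy equivalent to the wedge of the $S_i$ and of $l$ circles, where
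$$\mathrm{genus}(S_1) + \cdots + \mathrm{genus}(S_p) + l = g'.$$
The fundamental group of this wedge has the same image in $\Gamma'$ as that of $S$.

The surfaces $S_i$ that come from above the level miss $\Sigma$. Each of the others maps to $X_D \subset X \simeq \Sigma$ with some degree $d_i$. Intersecting with $\alpha$ gives $e = e \sum d_i$, so $\sum d_i = 1$. A surface that maps to $\Sigma$ with non-zero degree has genus at least $g$. As $g' < 2g$, exactly one $d_i$ is non-zero, say $d_1 = 1$, and $g' \geq g$. A map of degree one is $\pi_1$-surjective, so $S_1$ contributes the whole of $\Lambda$. The rest of the wedge contributes at most $2(g'-g) < 2h$ generators.
\end{proof}

We can now prove Theorem \ref{thm:main}. The locally flat surface of Section \ref{sec:stein} embeds in $M'$, so $\gt(\alpha) = g$ by Proposition \ref{prop:area}. Suppose that a smoothly embedded surface $S$ of genus less than $g+h$ represents $\alpha$. By Proposition \ref{prop:area}, it lifts to a cover $Y$ as in Proposition \ref{prop:rank}. It therefore embeds smoothly in some $W$, with normal Euler number $e$. This contradicts Lemma \ref{lem:stein}, so $\gs(\alpha) \geq g+h = \gt(\alpha)+h$. \qed

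\end{document}
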